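\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sp}{Sp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newtheorem{citethm}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
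\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[A Smith inequality for long bars]{A Smith inequality for long bars
and the growth of Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Smith inequality for the Floer barcode of a Hamiltonian
diffeomorphism of a closed monotone symplectic manifold in which bars below a
fixed length are not counted. It follows that, if the quantum cohomology is
semisimple, a single finite bar forces the volume of the graph of the $p$-th
iterate to grow at least linearly in the prime $p$. It also follows that, on
any closed monotone manifold, a Hamiltonian flow which is recurrent in Hofer's
metric consists of homological pseudo-rotations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin with a theorem of Shelukhin and two questions which it leaves open.
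Throughout, $(M^{2n},\omega)$ is a closed connected symplectic manifold which
is \emph{monotone}, in the sense that $[\omega]=2\lambda c_1(M)$ in
$H^2(M;\RR)$ for some $\lambda>0$. We call $M$ \emph{semisimple} if its even
quantum cohomology, over the Novikov field with ground field $\QQ$, is a
semisimple algebra. Projective spaces and complex Grassmannians are examples.

\begin{citethm}\label{thm:HZ}\cite[Theorem A]{Sh22}
Let $M$ be semisimple, and let $\phi$ be a nondegenerate Hamiltonian
diffeomorphism with more than $\dim H_*(M;\QQ)$ contractible fixed points.
Then $\phi$ has a simple periodic orbit of period $p$ for every sufficiently
large prime $p$.
\end{citethm}

Write $\Gamma(\phi)\subset M\times M$ for the graph of $\phi$, and $\|\phi\|$
for its Hofer norm. Volumes are measured in a fixed product metric.

\begin{question}\label{q:growth}
For $\phi$ as in Theorem~\ref{thm:HZ}, must the upper growth rate of
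$\vol\Gamma(\phi^k)$ be at least linear?
\end{question}

\begin{question}\label{q:recurrence}
Suppose that $\|\phi^{k_i}\|\to0$ for some sequence $k_i\to\infty$. Must $\phi$
have, homologically, the smallest possible number of periodic points?
\end{question}

We answer Question~\ref{q:growth} affirmatively, also for degenerate $\phi$.
We answer Question~\ref{q:recurrence} affirmatively for flows. For a single
diffeomorphism our answer to Question~\ref{q:recurrence} is only partial.

For a field $\KK$, let $\beta_1(\phi;\KK)\geq\beta_2(\phi;\KK)\geq\cdots$ be the
lengths of the finite bars in the Floer barcode of $\phi$, continued by zeros.
With $x_+=\max(x,0)$, put
\[
b_\eta(\phi;\KK)=\#\{j\mid\beta_j(\phi;\KK)>\eta\},\qquad
B_\eta(\phi;\KK)=\sum_j\bigl(\beta_j(\phi;\KK)-\eta\bigr)_+.
\]
We call $\phi$ \emph{imperfect} if $\beta_1(\phi;\QQ)>0$. A nondegenerate $\phi$
is imperfect exactly when it has more than $\dim H_*(M;\QQ)$ contractible fixed
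points. We call $\phi$ a \emph{homological pseudo-rotation} if none of the
iterates $\phi^m$, $m\geq1$, is imperfect.

Theorem~\ref{thm:HZ} rests on the Smith inequality \cite[Theorem D]{Sh22}
\begin{equation}\label{eq:total}
B_0(\phi^p;\FF_p)\geq p\,B_0(\phi;\FF_p).
\end{equation}
The left side of \eqref{eq:total} could be made up of many very short bars.
Such bars give no lower bound for volume or for the Hofer norm, which is why
\eqref{eq:total} does not answer either question. We show that
\begin{equation}\label{eq:long}
B_\eta(\phi^p;\FF_p)\geq p\sum_j\Bigl(\bigl(1-\tfrac{\eta}{\lambda}\bigr)
\beta_j(\phi;\FF_p)-\tfrac{\eta}{\lambda}\,w\Bigr)_+
\end{equation}
for all odd primes $p$ and all $0<\eta<\lambda$. Here $w$ depends only on $M$
and on a $C^2$ bound for a Hamiltonian generating $\phi$
(Theorem~\ref{thm:smith}). The proof uses the grading on the Tate complex of
$\phi^p$, which plays no role in \eqref{eq:total}. The grading lets us make the
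equivariant corrections to the Floer differential too small to affect the short
bars, at a controlled cost to the long ones.

\begin{theorem}\label{thm:growth}
Let $M$ be semisimple and let $\phi\in\Ham(M)$ be imperfect. There are
$\eta,c>0$ such that, for all sufficiently large primes $p$,
\[
b_\eta(\phi^p;\FF_p)\geq cp\qquad\text{and}\qquad\vol\Gamma(\phi^p)\geq cp.
\]
Consequently, every Hamiltonian diffeomorphism $\psi$ of $M$ either is a
homological pseudo-rotation or satisfies
$\limsup_{k\to\infty}\vol\Gamma(\psi^k)/k>0$.
\end{theorem}
(See Section~\ref{sec:growth} for the proof, and Example~\ref{ex:twist} for the
optimality of the linear rate on every $\CP^n$.)

The results on recurrence do not need semisimplicity.

\begin{theorem}\label{thm:flows}
Let $\phi^t$ be the flow of an autonomous Hamiltonian on $M$. If
\[
\liminf_{t\to\infty}\|\phi^t\|=0,
\]
then $\phi^t$ is a homological pseudo-rotation for every $t>0$.
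\end{theorem}

\begin{theorem}\label{thm:maps}
Let $\phi\in\Ham(M)$, and suppose that $\|\phi^{k_i}\|\to0$ for a sequence of
integers $k_i\to\infty$. Assume that one of the following holds:
\begin{enumerate}
\item\label{it:prime} the $k_i$ are prime;
\item\label{it:rate} the sequence $k_i^5\,\|\phi^{k_i}\|$ is bounded;
\item\label{it:vol} $M$ is semisimple and $\vol\Gamma(\phi^k)=O(k^{1.9})$.
\end{enumerate}
Then $\phi$ is a homological pseudo-rotation.
\end{theorem}
(Both theorems are proved in Section~\ref{sec:recurrence}.)

Lower bounds for the growth of symplectic maps go back to
Polterovich~\cite{Po02}, for manifolds with $\pi_2=0$. Frauenfelder and
Schlenk~\cite{FS05} obtained linear volume growth in the symplectic mapping
class of a Dehn twist. \c{C}ineli, Ginzburg and G\"urel~\cite{CGG-entropy}
showed that long bars bound volume from below, and we use their argument. What
Theorem~\ref{thm:growth} adds is a supply of long bars in the Hamiltonian group
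of a closed manifold such as $\CP^n$, with no hyperbolicity or genericity
assumption.

Question~\ref{q:recurrence} is a Hamiltonian counterpart, in any dimension, of
the theorem of Kolev and P\'erou\`eme~\cite{KP98} that a nontrivial recurrent
orientation-preserving homeomorphism of $S^2$ has exactly two fixed points.
Recurrent Hamiltonian diffeomorphisms are studied, under the name of
approximate identities, by Ginzburg and G\"urel~\cite{GG19}. They proved in the
opposite direction that pseudo-rotations of $\CP^n$ are recurrent for the
spectral norm~\cite{GG18}. Maps of finite order are treated by Atallah and
Shelukhin~\cite{AS23}. Recurrence is excluded in \cite{CGG-generic} for
$C^\infty$-generic maps, by means of hyperbolic periodic points.

\begin{remark}
Two earlier arguments are close in spirit to ours. \c{C}ineli, Ginzburg and
G\"urel~\cite{CGG-HZ} compare the Floer complexes of $\phi$ and $\phi^2$ while
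keeping track of both action and index. Shelukhin~\cite{Sh24} uses equivariant
Floer theory to bound spectral norms of $p$-power iterates from below on
aspherical manifolds.
\end{remark}

Section~\ref{sec:review} recalls torsion exponents and the algebra behind
\eqref{eq:total}. Section~\ref{sec:algebra} proves the algebraic form of
\eqref{eq:long}. Section~\ref{sec:applications} contains the geometry. After
stating the results we need from Floer theory (Section~\ref{sec:background}),
we deduce \eqref{eq:long} (Section~\ref{sec:smith}) and apply it to growth
(Section~\ref{sec:growth}) and to recurrence (Section~\ref{sec:recurrence}).

\section{Review of torsion exponents over the Novikov ring}\label{sec:review}

The material of this section is standard; compare \cite{UZ16,Sh22}. We include
the proofs because each step will be used again.

For a field $\KK$, let $\Lambda_\KK$ be the field of series
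$\sum_i a_iT^{E_i}$ with $a_i\in\KK$, $E_i\in\RR$ and $E_i\to\infty$. Let $\nu$ be
the valuation given by the smallest exponent which occurs, and let
$\Lambda^0_\KK=\{\nu\geq0\}$. For a matrix $D$, let $\nu(D)$ be the smallest
valuation of an entry.

Let $D$ be a matrix of rank $\rho$ over $\Lambda_\KK$. Pivoting repeatedly on an
entry of smallest valuation, we find invertible matrices $U,V$ over
$\Lambda^0_\KK$ such that $UDV$ is diagonal with nonzero entries
\[
T^{e_1(D)},\dots,T^{e_\rho(D)},\qquad e_1(D)\leq\dots\leq e_\rho(D).
\]
The $e_j(D)$ are the \emph{exponents} of $D$. They are determined by
\begin{equation}\label{eq:minors}
e_1(D)+\dots+e_j(D)=\min\{\nu(\Delta)\mid\Delta\text{ is a $j\times j$ minor of }D\}.
\end{equation}
In particular they do not change when $\KK$ is enlarged. If $D$ is an
$N\times N$ matrix over $\Lambda_\KK^0$ with $D^2=0$, then its homology is
\begin{equation}\label{eq:homology}
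(\Lambda_\KK^0)^{N-2\rho}\oplus\bigoplus_{j=1}^\rho\Lambda^0_\KK/(T^{e_j(D)}).
\end{equation}

\begin{lemma}\label{lem:minmax}
For $1\leq j\leq\rho$ we have
$e_j(D)=\max\{\nu(D-L)\mid\rank L<j\}$.
\end{lemma}
\begin{proof}
We may assume that $D$ is diagonal. Taking for $L$ the first $j-1$ diagonal
terms gives $\nu(D-L)=e_j(D)$. If $\nu(D-L)>e_j(D)$, then the upper left
$j\times j$ block of $L$ is the corresponding block of $D$ multiplied by a matrix
$1+P$ with $\nu(P)>0$. So $\rank L\geq j$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $D$ and $D'$ be matrices of the same size and the same rank $\rho$, and let
$1\leq j\leq\rho$.
\begin{enumerate}
\item\label{it:close} If $\nu(D-D')\geq\eta$, then
$\min(e_j(D),\eta)=\min(e_j(D'),\eta)$.
\item\label{it:weights} Suppose that $D'_{xy}=T^{a(x)-a(y)}D_{xy}$, where the
real numbers $a(x)$, $a(y)$ attached to the rows and columns all lie in an
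interval of length $W$. Then $e_j(D')\geq e_j(D)-W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $L$ of rank less than $j$ with $\nu(D-L)=e_j(D)$. In the first case
$\nu(D'-L)\geq\min(e_j(D),\eta)$, so $e_j(D')\geq\min(e_j(D),\eta)$. Exchanging
$D$ and $D'$ gives the equality. In the second case put
$L'_{xy}=T^{a(x)-a(y)}L_{xy}$. Then $\rank L'=\rank L$ and
$\nu(D'-L')\geq e_j(D)-W$.
\end{proof}

Now let $D_0,\dots,D_m$ be matrices of the same size over $\Lambda_\KK^0$, and
let $z$ be an indeterminate. We regard
\[
D=D_0+zD_1+\dots+z^mD_m
\]
as a matrix over $\Lambda^0_{\KK(z)}$, so that $\nu(z)=0$. We call $D$ a
\emph{deformation} of $D_0$ if $\rank D=\rank D_0$.

\begin{lemma}\label{lem:specialize}
If $D$ is a deformation of $D_0$, then $\sum_je_j(D)\leq\sum_je_j(D_0)$.
\end{lemma}
\begin{proof}
A minor of $D$ is a series in $T$ with coefficients in $\KK[z]$. Setting $z=0$
gives the corresponding minor of $D_0$, and can only raise the valuation. Apply
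\eqref{eq:minors} with $j$ equal to the common rank.
\end{proof}

The Tate differential of $\phi^p$ is a deformation of two copies of its Floer
differential. Its positive exponents are the bar lengths of $\phi$ multiplied by
$p$, each taken twice. So Lemma~\ref{lem:specialize} gives \eqref{eq:total}. The
following example shows that, for an arbitrary deformation, the small exponents
of $D_0$ cannot be left out.

\begin{example}\label{ex:chain}
Let $D$ be the $N\times N$ matrix with $T^\epsilon$ on the diagonal and $z$
immediately above it. All exponents of $D_0$ equal $\epsilon$, while the
exponents of $D$ are $0,\dots,0,N\epsilon$.
\end{example}

\section{Long exponents of graded deformations}\label{sec:algebra}

In Example~\ref{ex:chain} a large exponent is assembled from a long chain of
small ones. A grading limits the length of such a chain.

\begin{definition}\label{def:graded}
Let $\lambda>0$. A deformation $D=\sum_iz^iD_i$ is \emph{$\lambda$-graded of width
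at most $W$} if there are real numbers $a(x)$, $a(y)$ attached to its rows and
columns, all lying in an interval of length $W$, such that
\[
(D_i)_{xy}\in\KK\cdot T^{a(x)-a(y)+\lambda(1-i)}\qquad\text{for all }i,x,y.
\]
\end{definition}

\begin{theorem}\label{thm:algebra}
Let $D$ be a $\lambda$-graded deformation of $D_0$ of width at most $W$. Then for
$0\leq\eta<\lambda$,
\[
\sum_j\bigl(e_j(D_0)-\eta\bigr)_+\ \geq\
\sum_j\Bigl(\bigl(1-\tfrac\eta\lambda\bigr)e_j(D)-\tfrac\eta\lambda\,W\Bigr)_+.
\]
\end{theorem}

We compare both sides with the exponents of the matrix
\[
D^\eta=\sum_iz^iT^{i\eta}D_i,
\]
in which the deformation parameter has been given valuation $\eta$. Put
$s=\eta/\lambda$, so that $0\leq s<1$.

\begin{proposition}\label{prop:rescale}
The matrix $D^\eta$ has the same rank as $D$, and
\[
e_j(D^\eta)-\eta\geq(1-s)e_j(D)-sW\qquad\text{for all }j.
\]
\end{proposition}
\begin{proof}
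Let $\sigma$ be the automorphism of $\Lambda_{\KK(z)}$ which fixes $\KK(z)$ and
sends $T^E$ to $T^{(1-s)E}$. Then $\sigma(D)$ has the same rank as $D$, and
$e_j(\sigma(D))=(1-s)e_j(D)$.

Let $E=a(x)-a(y)+\lambda(1-i)$ be the power of $T$ in $(D_i)_{xy}$. Multiplying
this equation by $s$ and rearranging gives
\[
E+i\eta=(1-s)E+s\bigl(a(x)-a(y)\bigr)+\eta.
\]
The last two terms do not depend on $i$. Hence
\[
(D^\eta)_{xy}=T^\eta\cdot T^{sa(x)-sa(y)}\,\sigma(D)_{xy}.
\]
This shows that the ranks agree. The inequality follows from
Lemma~\ref{lem:compare}\eqref{it:weights}, applied with the weights $sa$.
\end{proof}

\begin{proposition}\label{prop:truncate}
We have $\sum_j(e_j(D^\eta)-\eta)_+\leq\sum_j(e_j(D_0)-\eta)_+$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:rescale}, $D^\eta$ is a deformation of $D_0$. So
Lemma~\ref{lem:specialize} gives
\[
\sum_je_j(D^\eta)\leq\sum_je_j(D_0).
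\]
The $D_i$ have entries in $\Lambda^0_\KK$, so $\nu(D^\eta-D_0)\geq\eta$. By
Lemma~\ref{lem:compare}\eqref{it:close},
\[
\sum_j\min(e_j(D^\eta),\eta)=\sum_j\min(e_j(D_0),\eta).
\]
Subtract, using $e-\min(e,\eta)=(e-\eta)_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Take positive parts in Proposition~\ref{prop:rescale}, sum over $j$, and apply
Proposition~\ref{prop:truncate}.
\end{proof}

\begin{remark}
The theorem is sharp. For $0<\epsilon<\lambda$, the matrix of
Example~\ref{ex:chain} is $\lambda$-graded of width $N(\lambda-\epsilon)$: give the
$j$-th row the weight $-j(\lambda-\epsilon)$ and the $j$-th column the weight
$-(j-1)(\lambda-\epsilon)$. Both sides of the inequality are then equal to
$N(\epsilon-\eta)_+$.
\end{remark}

\section{Applications to Hamiltonian dynamics}\label{sec:applications}

All Hamiltonians are smooth and $1$-periodic in time, and all Floer complexes
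are generated by contractible orbits. We write $\phi_H$ for the time-one map of
$H$, and $|H|_{C^2}$ for $\max_t\|H_t\|_{C^2}$. The Hofer distance
$d(\phi,\psi)=\|\phi\psi^{-1}\|$ is bi-invariant.

\subsection{Background on Floer barcodes}\label{sec:background}

\subsubsection{Action and index}
Let $x$ be a nondegenerate contractible $k$-periodic orbit of $H$, and let $v$
be a disk bounding $x$. The action is
\[
\cA(x,v)=\int_0^kH_t(x(t))\,dt-\int_v\omega.
\]
We normalize the Conley--Zehnder index $\mu(x,v)$ so that attaching a sphere
$A$ to $v$ changes it by $-2c_1(A)$. Then
\[
a(x)=\cA(x,v)-\lambda\mu(x,v)
\]
does not depend on $v$. It is a version of the augmented action of \cite{GG09}.
The energy of a Floer cylinder is a difference of actions and its Fredholm index
is the corresponding difference of indices. So a cylinder of index $\ell$ from
$x$ to $y$ has energy
\begin{equation}\label{eq:energy}
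a(x)-a(y)+\lambda\ell.
\end{equation}

\subsubsection{Bar lengths}
Suppose that $\phi=\phi_H$ is nondegenerate. Its Floer complex over
$\Lambda^0_\KK$ is free on the contractible $1$-periodic orbits, and the
differential counts cylinders of index $1$ with weight $T^{\mathrm{energy}}$.
The bar lengths $\beta_j(\phi;\KK)$ are the exponents of this differential,
listed in \emph{decreasing} order and continued by zeros. Energies are positive,
so by \eqref{eq:homology} the number of contractible fixed points is
\begin{equation}\label{eq:count}
\dim H_*(M;\KK)+2\,b_0(\phi;\KK).
\end{equation}

\begin{citethm}\label{thm:stability}\cite{Us13,UZ16,KS21}
The numbers $\beta_j(\phi;\KK)$ depend only on $\phi$ and $\KK$. They extend to
functions on all of $\Ham(M)$ which vanish at the identity and satisfy
\[
|\beta_j(\phi;\KK)-\beta_j(\psi;\KK)|\leq2\,d(\phi,\psi).
\]
\end{citethm}

\begin{lemma}\label{lem:continuity}
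Let $\phi\in\Ham(M)$ and $\eta>0$.
\begin{enumerate}
\item\label{it:finite} The number $B_\eta(\phi;\KK)$ is bounded independently of
$\KK$, and $B_\eta(\,\cdot\,;\KK)$ is continuous for the Hofer metric.
\item\label{it:shift} If $d(\phi,\psi)\leq\eta/4$, then
$B_\eta(\phi;\KK)\leq B_{\eta/2}(\psi;\KK)$.
\item\label{it:fields} For each $j$, $\beta_j(\phi;\FF_p)\to\beta_j(\phi;\QQ)$ as
$p\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a nondegenerate map within distance $\eta/4$ of $\phi$, with $N$ fixed
points, say. By Theorem~\ref{thm:stability}, every $\psi$ within distance
$\eta/4$ of $\phi$ has $\beta_j(\psi;\KK)\leq\eta$ for $j>N$. So near $\phi$ the
function $B_\eta$ is a sum of $N$ continuous functions, and
$B_\eta(\phi;\KK)\leq2N\|\phi\|$. This proves \eqref{it:finite}.
Part~\eqref{it:shift} holds term by term.

The constant in Theorem~\ref{thm:stability} does not depend on $\KK$, so it
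suffices to prove \eqref{it:fields} for nondegenerate $\phi$. The Floer
differential is then defined over $\ZZ$. By \eqref{eq:energy}, each of its
minors is an integer times a power of $T$. If $p$ divides none of the nonzero
integers arising in this way, then \eqref{eq:minors} gives the same exponents
over $\FF_p$ as over $\QQ$.
\end{proof}

Semisimplicity enters only through the following bound. It combines
\cite[Theorem B]{Sh22} with the fact, used in the proof of
\cite[Theorem A]{Sh22}, that semisimplicity in characteristic zero persists in
all large characteristics.

\begin{citethm}\label{thm:bounded}\cite{Sh22}
If $M$ is semisimple, there are constants $K$ and $p_0$ such that
$\beta_1(\psi;\FF_p)\leq K$ for all $\psi\in\Ham(M)$ and all primes $p\geq p_0$.
\end{citethm}

\subsubsection{The Tate complex}
Let $p$ be an odd prime, and suppose that $\phi^p$ is nondegenerate, where
$\phi=\phi_H$. Then $\phi$ is nondegenerate as well. Let $\cO$ be the set of
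contractible $p$-periodic orbits of $H$. Time translation gives an action of
$\ZZ/p$ on the loop space. The associated \emph{Tate complex} is the free module
over $\Lambda^0_{\FF_p((u))}$ on the symbols $x$ and $x\theta$, for $x\in\cO$,
with a differential $\hat d$. Give $x$, $\theta$ and $u$ the weights $0$, $1$
and $2$.

\begin{citethm}\label{thm:tate}\cite{Sh22}
Write $\hat d=\sum_{i\geq0}d_i$, where $d_i$ raises the weight by $i$.
\begin{enumerate}[label=(T-\arabic*),ref=(T-\arabic*)]
\item\label{T1} The coefficients of $d_i$ are counts of Floer cylinders for $H$
of Fredholm index $1-i$, for $i$-dimensional families of almost complex
structures. Each cylinder is counted with weight $T^{\mathrm{energy}}$.
\item\label{T2} On the span of the $x$, and on the span of the $x\theta$, the map
$d_0$ is up to sign a Floer differential of $\phi^p$.
\item\label{T3} With $\Lambda^0=\Lambda^0_{\FF_p((u))}$, the homology of $\hat d$
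is isomorphic to
\[
(\Lambda^0)^{2\dim H_*(M;\FF_p)}\oplus
\bigoplus_j\bigl(\Lambda^0/(T^{p\beta_j(\phi;\FF_p)})\bigr)^{2}.
\]
\end{enumerate}
\end{citethm}

Properties \ref{T1} and \ref{T2} are part of the construction of the complex.
Property~\ref{T3} is established in the proof of \cite[Theorem D]{Sh22}. It
comes from the map $x\mapsto x^{\otimes p}$ followed by the equivariant pants
product. That product is due to Seidel~\cite{Se15} for $p=2$ and to Shelukhin
and Zhao~\cite{SZ21} in general.

\subsection{The Smith inequality for long bars}\label{sec:smith}

\begin{theorem}\label{thm:smith}
For every $R>0$ there is a constant $w>0$, depending only on $M$ and $R$, such
that \eqref{eq:long} holds for all $\phi=\phi_H$ with $|H|_{C^2}<R$, all odd
primes $p$ and all $0<\eta<\lambda$.
\end{theorem}

To apply Theorem~\ref{thm:algebra} we need to bound the width of the Tate
complex. This is the only place where we use that $[\omega]=2\lambda c_1(M)$ holds
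in $H^2(M;\RR)$, and not only on spheres.

\begin{proposition}\label{prop:width}
For every $R>0$ there is a constant $w>0$ such that $|a(x)|\leq wk/2$ whenever
$|H|_{C^2}<R$, $k\geq1$, and $x$ is a nondegenerate contractible $k$-periodic
orbit of $H$.
\end{proposition}
\begin{proof}
Fix a compatible almost complex structure and a Hermitian connection on $TM$,
with first Chern form $\kappa$. There is a $1$-form $\alpha$ on $M$ with
$\omega-2\lambda\kappa=d\alpha$. In this proof the implied constants depend only on
these choices and on $R$.

For a path $\Psi$ in $\Sp(2n)$ starting at the identity, let $m(\Psi)$ be
$1/\pi$ times the total change in the argument of the determinant of its unitary
part. We choose the sign of $m$ to match our convention for $\mu$. It is
standard that $m$ is a continuous quasimorphism on the universal cover of
$\Sp(2n)$, and that it differs from the Conley--Zehnder index by a bounded
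amount \cite{BG92,SaZe92}. If $U$ is a path of unitary matrices, then
$m(U\Psi)=m(U)+m(\Psi)$.

Let $\Psi$ be the linearized flow along $x$ over the interval $[0,k]$, written
in a parallel unitary frame. It solves a linear differential equation whose
coefficients are $O(1)$. So in the universal cover it is a product of $k$
elements of a fixed compact set, and $m(\Psi)=O(k)$.

Now choose a unitary frame which extends over a bounding disk $v$ and agrees
with the parallel frame at time $0$. In this frame the linearized flow is
$U\Psi$, where $U$ describes parallel transport. By Stokes' theorem on the
determinant line bundle, $m(U)=-2\int_v\kappa$. Therefore
\[
\mu(x,v)=-2\int_v\kappa+O(k).
\]
It follows that
\[
a(x)=\int_0^kH_t(x(t))\,dt-\int_v(\omega-2\lambda\kappa)+O(k)
=\int_0^kH_t(x(t))\,dt-\int_x\alpha+O(k).
\]
Both integrals are $O(k)$, because $H$ and the speed of $x$ are bounded.
\end{proof}

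\begin{proof}[Proof of Theorem~\ref{thm:smith}]
Let $w$ be as in Proposition~\ref{prop:width}. Suppose first that $\phi^p$ is
nondegenerate. Adjoin a square root $z$ of $u$, and write $\hat d$ in the basis
consisting of the elements $x$ and $z^{-1}x\theta$. These all have weight zero,
so the matrix of $\hat d$ has the form $D=\sum_iz^iD_i$, with $D_i$ a matrix over
$\Lambda^0_{\FF_p}$. Attach the number $a(x)$ to both $x$ and $z^{-1}x\theta$.

By \ref{T1} and \eqref{eq:energy}, the entry of $D_i$ which counts cylinders from
$x$ to $y$ is a scalar multiple of $T^{a(x)-a(y)+\lambda(1-i)}$. Energies are
nonnegative and $\cO$ is finite, so $D_i=0$ for large $i$. By \ref{T2} and
\ref{T3}, the homologies of $D_0$ and $D$ have free parts of the same rank. So
$\rank D=\rank D_0$, by \eqref{eq:homology}. Thus $D$ is a $\lambda$-graded
deformation of $D_0$. Its width is at most $wp$, by
Proposition~\ref{prop:width}.

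The exponents of $D_0$ are the positive numbers $\beta_j(\phi^p;\FF_p)$, each
taken twice. The positive exponents of $D$ are the positive numbers
$p\beta_j(\phi;\FF_p)$, each taken twice. Theorem~\ref{thm:algebra} gives
\[
2B_\eta(\phi^p;\FF_p)\geq2\sum_j\Bigl(\bigl(1-\tfrac\eta\lambda\bigr)
p\beta_j(\phi;\FF_p)-\tfrac\eta\lambda\,wp\Bigr)_+,
\]
which is \eqref{eq:long}.

For general $H$, fix $p$ and choose $H_i\to H$ in $C^2$ with $|H_i|_{C^2}<R$ and
$\phi_{H_i}^p$ nondegenerate. Then $\phi_{H_i}\to\phi$ and
$\phi_{H_i}^p\to\phi^p$ in the Hofer metric. The right side of \eqref{eq:long} is
$p(1-\eta/\lambda)B_{\eta'}(\phi;\FF_p)$, where $\eta'=\eta w/(\lambda-\eta)>0$.
So both sides pass to the limit, by
Lemma~\ref{lem:continuity}\eqref{it:finite}.
\end{proof}

We will use the theorem in the following form.

\begin{proposition}\label{prop:linear}
Let $\phi$ be imperfect and let $R>0$. There are $\eta,c,\delta>0$ and $p_1$ such
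that
\[
B_\eta(\psi^p;\FF_p)\geq cp
\]
for all primes $p\geq p_1$ and all $\psi=\phi_G$ with $|G|_{C^2}<R$ and
$d(\psi,\phi)<\delta$.
\end{proposition}
\begin{proof}
Let $b=\beta_1(\phi;\QQ)>0$ and $\delta=b/8$. By
Lemma~\ref{lem:continuity}\eqref{it:fields}, there is $p_1\geq3$ such that
$\beta_1(\phi;\FF_p)\geq3b/4$ for $p\geq p_1$. Then
$\beta_1(\psi;\FF_p)\geq b/2$, by Theorem~\ref{thm:stability}. Let $w$ be as in
Theorem~\ref{thm:smith}, and put $\eta=\lambda b/(4b+4w)$. Keeping only the term
$j=1$ in \eqref{eq:long}, we get
\[
B_\eta(\psi^p;\FF_p)\geq p\Bigl(\frac b2-\frac\eta\lambda\Bigl(\frac b2+w\Bigr)\Bigr)
\geq\frac{pb}{4}.\qedhere
\]
\end{proof}

\subsection{Volume growth}\label{sec:growth}

The next lemma is the Crofton argument of \cite{CGG-entropy}. We recall the
proof because we need the constant to be independent of the field.

\begin{lemma}\label{lem:crofton}
For every $\eta>0$ there is a constant $C_\eta$ such that
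$b_\eta(\psi;\KK)\leq C_\eta\vol\Gamma(\psi)$ for all $\psi\in\Ham(M)$ and all
fields $\KK$.
\end{lemma}
\begin{proof}
Choose functions $f_1,\dots,f_N$ whose differentials span $T^*M$ at every point.
For $s\in\RR^N$, let $\chi_s$ be the time-one map of $\sum_is_if_i$. Choose a
closed ball $S\subset\RR^N$ about the origin so small that $\|\chi_s\|<\eta/2$ for
$s\in S$, and that
\[
F(s,x)=(x,\chi_s(x))
\]
is a submersion to $M\times M$ on a neighborhood of $S\times M$.

For almost every $s\in S$, the graph $\Gamma(\chi_s)$ is transverse to
$\Gamma(\psi)$, which means that $\chi_s^{-1}\psi$ is nondegenerate. By
Theorem~\ref{thm:stability}, $b_0(\chi_s^{-1}\psi;\KK)\geq b_\eta(\psi;\KK)$. So by
\eqref{eq:count} the two graphs meet in at least $2b_\eta(\psi;\KK)$ points.

Let $\Sigma=F^{-1}(\Gamma(\psi))\subset S\times M$. It has dimension $N$, and we
have just bounded from below the size of almost every fiber of the projection
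$\Sigma\to S$. The area formula gives
$2b_\eta(\psi;\KK)\vol S\leq\vol\Sigma$.

The product metric on $S\times M$ is bi-Lipschitz to a metric for which $F$ is a
Riemannian submersion, and the fibers of $F$ have bounded volume by compactness.
Hence $\vol\Sigma\leq C\vol\Gamma(\psi)$, with $C$ independent of $\psi$.
\end{proof}

If $M$ is semisimple, then Theorem~\ref{thm:bounded} and
Lemma~\ref{lem:crofton} give
\begin{equation}\label{eq:volume}
B_\eta(\psi;\FF_p)\leq K\,b_\eta(\psi;\FF_p)\leq KC_\eta\vol\Gamma(\psi)
\end{equation}
for all $\psi\in\Ham(M)$ and all $p\geq p_0$.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Write $\phi=\phi_H$ and choose $R>|H|_{C^2}$. Proposition~\ref{prop:linear} bounds
$B_\eta(\phi^p;\FF_p)$ from below by a positive multiple of $p$, for all large
$p$. Both inequalities now follow from \eqref{eq:volume}. For the last
assertion, apply them to an imperfect iterate $\phi=\psi^m$.
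\end{proof}

\begin{example}\label{ex:twist}
Let $h$ generate a nontrivial action of $\RR/\ZZ$ on $\CP^n$ by isometries
$r_\tau$. Let $h_0$ be an interior value of $h$, and put $H=(h-h_0)^2$. The flow
of $H$ is
\[
\phi^t(x)=r_{2t(h(x)-h_0)}(x).
\]
Its derivative is the sum of an isometry and a map of rank at most one and norm
$O(t)$. So $\vol\Gamma(\phi^t)=O(t)$.

On the other hand, the superlevel sets of $H$ at small positive levels are
disconnected, so the Morse barcode of $H$ has a finite bar. For small $t>0$ the
Hamiltonian $tH$ has no nonconstant orbits of period at most $1$. The comparison
of Morse and Floer boundary depths in \cite{Us13} then shows that $\phi^t$ is
imperfect. So the linear rate in Theorem~\ref{thm:growth} cannot be improved.
\end{example}

\subsection{Recurrence}\label{sec:recurrence}

An element of a flow is a $p$-th power for every $p$. So for flows the
restriction to prime iterates costs nothing.

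\begin{proof}[Proof of Theorem~\ref{thm:flows}]
Let $H$ generate the flow. Suppose that $\phi^{t_0}$ is imperfect for some
$t_0>0$. We will show that $\liminf_{t\to\infty}\|\phi^t\|>0$. Apply
Proposition~\ref{prop:linear} to $\phi^{t_0}$, with some $R>2t_0|H|_{C^2}$.

By the prime number theorem we can choose primes $p(t)$ with $t/p(t)\to t_0$ as
$t\to\infty$. The map $\psi_t=\phi^{t/p(t)}$ is generated by $(t/p(t))H$, and
\[
d(\psi_t,\phi^{t_0})\leq|t/p(t)-t_0|\,(\max H-\min H)\longrightarrow0.
\]
So the proposition applies to $\psi_t$ and $p(t)$ for all large $t$, and gives
$B_\eta(\phi^t;\FF_{p(t)})>0$. This means that $\beta_1(\phi^t;\FF_{p(t)})>\eta$.
By Theorem~\ref{thm:stability}, $\|\phi^t\|>\eta/2$.
\end{proof}

For a single map we look instead for a prime close to a multiple of a return
time.

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Suppose that $\psi=\phi^m$ is imperfect for some $m\geq1$. By
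Proposition~\ref{prop:linear} there are $\eta,c>0$ with
$B_\eta(\psi^p;\FF_p)\geq cp$ for all large primes $p$. It suffices to find primes
$p_i\to\infty$ and integers $r_i$ such that
\begin{equation}\label{eq:choice}
\|\phi^{p_i-r_i}\|\longrightarrow0\qquad\text{and}\qquad
B_{\eta/2}(\psi^{r_i};\FF_{p_i})=o(p_i).
\end{equation}
Indeed, we then have
$d(\psi^{p_i},\psi^{r_i})\leq m\|\phi^{p_i-r_i}\|\to0$. So
Lemma~\ref{lem:continuity}\eqref{it:shift} gives
$B_\eta(\psi^{p_i};\FF_{p_i})=o(p_i)$, which is a contradiction.

In case \eqref{it:prime}, take $p_i=k_i$ and $r_i=0$.

In case \eqref{it:rate}, we use Heath-Brown's form of Linnik's
theorem~\cite{HB92}: there is an absolute constant $C$ such that, for every $k$,
some prime $p\leq Ck^{5.5}$ is congruent to $1$ modulo $k$. Let $p_i$ be such a
prime for $k_i$, and let $r_i=1$. Then $p_i>k_i$, and
\[
\|\phi^{p_i-1}\|\leq\frac{p_i-1}{k_i}\,\|\phi^{k_i}\|
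\leq Ck_i^{4.5}\,\|\phi^{k_i}\|\longrightarrow0.
\]
The numbers $B_{\eta/2}(\psi;\FF_{p_i})$ are bounded, by
Lemma~\ref{lem:continuity}\eqref{it:finite}. So \eqref{eq:choice} holds.

In case \eqref{it:vol}, we use the theorem of Baker, Harman and
Pintz~\cite{BHP01} that the interval $[k-k^{0.525},k]$ contains a prime for all
large $k$. Let $p_i$ be such a prime for $k_i$, and let $r_i=p_i-k_i$. The first
condition in \eqref{eq:choice} holds by hypothesis. The graphs of a map and of its
inverse have the same volume, so \eqref{eq:volume} gives
\[
B_{\eta/2}(\psi^{r_i};\FF_{p_i})=O\bigl((1+|r_i|)^{1.9}\bigr)
=O\bigl(k_i^{0.9975}\bigr)=o(p_i).\qedhere
\]
\end{proof}

\begin{remark}
We do not know whether the extra hypotheses in Theorem~\ref{thm:maps} can be
dropped, or whether the bounds in Theorem~\ref{thm:growth} hold for all large
iterates. The natural attempt is to apply \eqref{eq:long} once for each prime
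factor of $k$. This fails because each application gives information only in its
own characteristic, and because the constant $w$ grows when $\phi$ is replaced by
an iterate.
\end{remark}

\begin{thebibliography}{CGG24b}

\bibitem[AS23]{AS23}
M.~S. Atallah and E.~Shelukhin, \emph{Hamiltonian no-torsion}, Geom. Topol.
\textbf{27} (2023).

\bibitem[BG92]{BG92}
J.~Barge and \'E.~Ghys, \emph{Cocycles d'Euler et de Maslov}, Math. Ann.
\textbf{294} (1992).

\bibitem[BHP01]{BHP01}
R.~C. Baker, G.~Harman and J.~Pintz, \emph{The difference between consecutive
primes, II}, Proc. London Math. Soc. (3) \textbf{83} (2001).

\bibitem[CGG22]{CGG-HZ}
E.~\c{C}ineli, V.~L. Ginzburg and B.~Z. G\"urel, \emph{Another look at the
Hofer--Zehnder conjecture}, J. Fixed Point Theory Appl. \textbf{24} (2022).

\bibitem[CGG24a]{CGG-entropy}
\bysame, \emph{Topological entropy of Hamiltonian diffeomorphisms: a persistence
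homology and Floer theory perspective}, Math. Z. \textbf{308} (2024).

\bibitem[CGG24b]{CGG-generic}
\bysame, \emph{On the generic behavior of the spectral norm}, Pacific J. Math.
\textbf{328} (2024).

\bibitem[FS05]{FS05}
U.~Frauenfelder and F.~Schlenk, \emph{Volume growth in the component of the
Dehn--Seidel twist}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem[GG09]{GG09}
V.~L. Ginzburg and B.~Z. G\"urel, \emph{Action and index spectra and periodic
orbits in Hamiltonian dynamics}, Geom. Topol. \textbf{13} (2009).

\bibitem[GG18]{GG18}
\bysame, \emph{Hamiltonian pseudo-rotations of projective spaces}, Invent. Math.
\textbf{214} (2018).

\bibitem[GG19]{GG19}
\bysame, \emph{Approximate identities and Lagrangian Poincar\'e recurrence},
Arnold Math. J. \textbf{5} (2019), arXiv:1812.00299.

\bibitem[HB92]{HB92}
D.~R. Heath-Brown, \emph{Zero-free regions for Dirichlet $L$-functions, and the
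least prime in an arithmetic progression}, Proc. London Math. Soc. (3)
\textbf{64} (1992).

\bibitem[KP98]{KP98}
B.~Kolev and M.-C. P\'erou\`eme, \emph{Recurrent surface homeomorphisms}, Math.
Proc. Cambridge Philos. Soc. \textbf{124} (1998), arXiv:math/0303258.

\bibitem[KS21]{KS21}
A.~Kislev and E.~Shelukhin, \emph{Bounds on spectral norms and barcodes}, Geom.
Topol. \textbf{25} (2021).

\bibitem[Po02]{Po02}
L.~Polterovich, \emph{Growth of maps, distortion in groups and symplectic
geometry}, Invent. Math. \textbf{150} (2002).

\bibitem[SaZe92]{SaZe92}
D.~Salamon and E.~Zehnder, \emph{Morse theory for periodic solutions of
Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45}
(1992).

\bibitem[Se15]{Se15}
P.~Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer
cohomology}, Geom. Funct. Anal. \textbf{25} (2015).

\bibitem[Sh22]{Sh22}
E.~Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. (2)
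\textbf{195} (2022).

\bibitem[Sh24]{Sh24}
\bysame, \emph{A symplectic Hilbert--Smith conjecture}, preprint, 2024.

\bibitem[ShZh21]{SZ21}
E.~Shelukhin and J.~Zhao, \emph{The $\ZZ/(p)$-equivariant product-isomorphism in
fixed point Floer cohomology}, J. Symplectic Geom. \textbf{19} (2021).

\bibitem[Us13]{Us13}
M.~Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm.
Sup\'er. (4) \textbf{46} (2013).

\bibitem[UZ16]{UZ16}
M.~Usher and J.~Zhang, \emph{Persistent homology and Floer--Novikov theory},
Geom. Topol. \textbf{20} (2016).

\end{thebibliography}
\end{document}
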